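\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\bar{\mathbb Q}_p}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sA}{\mathsf A}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sv}{\mathsf v}
\newcommand{\bL}{\mathbf L}
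\newcommand{\bM}{\mathbf M}
\newcommand{\bh}{\mathbf h}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{$p$-adic heights of generalized Heegner cycles at all primes of finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic Gross--Zagier formula for a newform $f$ of weight $2r>2$ and an unramified imaginary quadratic Hecke character of infinity type $(2k,0)$, $0\le k<r$, at every prime $p$ where $f$ has finite slope. The prime may be split, inert or ramified, it may be $2$ or $3$, and it may divide the level. The slope is arbitrary. We prove the formula as an identity of vectors in a Dieudonn\'e module, so that it also covers $\theta$-critical refinements, which define no height pairing.
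\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f=\sum a_nq^n$ be a normalized newform of weight $2r>2$ on $\Gamma_0(N)$, and let $K$ be an imaginary quadratic field of odd discriminant $D$ in which the primes dividing $N$ split. Let $\chi$ be an unramified Hecke character of $K$ with $\chi((\gamma))=\gamma^{2k}$, where $0\le k<r$. The Rankin--Selberg $L$-function $L(f,\chi,s)$ vanishes at its center $s=r+k$. Suppose that $p\nmid N$ is odd, that $p$ splits in $K$, and that $f$ is ordinary at $p$. Then Nekov\'a\v r \cite{Nek} (for $k=0$) and Shnidman \cite{Shn} (for $k>0$) identify the derivative of the corresponding $p$-adic $L$-function with the $p$-adic height of a generalized Heegner cycle.

We remove these conditions on $p$. All that we keep is the finite slope condition $p^2\nmid N$, which is needed to define the $p$-adic $L$-function. Fix embeddings of $\bar\Q$ in $\C$ and $\Qb$, and put
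\[
\Pi(X)=\begin{cases}X^2-a_pX+p^{2r-1}&p\nmid N,\\ X-a_p&p\,\|\,N,\end{cases}
\qquad d=\deg\Pi .
\]
A \emph{refinement} of $f$ is a root $\alpha$ of $\Pi$. Its complex absolute values are $p^{r-1/2}$ if $p\nmid N$, and $\alpha=\pm p^{r-1}$ if $p\,\|\,N$. Throughout, $N_0$ is the prime-to-$p$ part of $N$, $H$ is the Hilbert class field of $K$, and
\[
t=r-k-1,\quad \Delta=|D|,\quad \xi=\left(\tfrac D\cdot\right),\quad h=[H:K],\quad u=\tfrac12\#\cO_K^\times,\quad \bar\chi(\fa)=\chi(\bar\fa).
\]

\subsection{Generalized Heegner cycles}
The cycles of \cite{BDP} and \cite{Shn} lie in fibers above Heegner points of the product of a Kuga--Sato variety with a power of a CM elliptic curve. We recall their cohomology classes in Section \ref{cycles}. Averaging their Abel--Jacobi images against $\chi^{-1}$ and $\bar\chi^{-1}$, and projecting to the $f$-isotypic part, gives the Selmer classes $z_{f,\chi}$ and $z_{f,\bar\chi}$ over $H$ considered in \cite{Shn}.

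Let $\DD$ be the two-dimensional filtered $(\varphi,\sN)$-module of $f$ at $p$, with coefficients in $\Qb$. Its Hodge line is spanned by the class $\omega_f$ of $f$. Each line $W\subset\DD$ not containing $\omega_f$ determines a cyclotomic $p$-adic height pairing $\langle\,,\rangle_W$ \cite{Nekht}. These pairings fit together: there is a unique vector $\bh(z_{f,\chi},z_{f,\bar\chi})\in\DD$ such that
\begin{equation}\label{vech}
\bh(z_{f,\chi},z_{f,\bar\chi})\equiv\langle z_{f,\chi},z_{f,\bar\chi}\rangle_W\cdot\omega_f \pmod W\qquad\text{for all such }W .
\end{equation}
A refinement $\alpha$ determines the eigenline $W_\alpha=\DD^{\varphi=\alpha}$. We call $\alpha$ \emph{$\theta$-critical} if $\omega_f\in W_\alpha$. Otherwise we write $\langle\,,\rangle_\alpha$ for the pairing attached to $W_\alpha$. Finally, set $\HH=\DD$ if $p\nmid N$ and $\HH=\DD/W_\alpha$ if $p\,\|\,N$, and let $U$ act on $\HH$ as $p^{2r-1}\varphi^{-1}$.

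\subsection{The $p$-adic $L$-function}
Write $\Theta=\sum_\fa\chi(\fa)q^{\Nm\fa}=\sum r_\chi(n)q^n$, with the usual constant term when this is an Eisenstein series. For a newform $g$ of weight $w$ and level $N_0$, put
\[
L(g,\chi,s)=L^{(N_0)}(2s+1-w-2k,\xi)\sum_{n\ge1}a_n(g)r_\chi(n)n^{-s}.
\]
Its algebraic part at $s=w/2+k+\sigma$ is
\[
L^{\rm alg}(g,\sigma)=\frac{(-1)^\sigma\Delta^{2\sigma+1/2}\,\Gamma(s)\Gamma(s-2k)\,L(g,\chi,s)}{(2\pi)^{2\sigma+1}(4\pi)^{w-1}\langle g,g\rangle_{N_0}} .
\]
We use the Euler factors
\[
\cE_i(X)=\prod_{\fp\mid p}\Bigl(1-\chi(\fp)\bigl(p^i/X\bigr)^{\deg\fp}\Bigr),\qquad
S(X)=\begin{cases}1-p^{2r-2}/X^2&p\nmid N,\\-1&p\,\|\,N.\end{cases}
\]

In positive slope the critical values of $f$ alone need not determine a $p$-adic $L$-function, so one lets the weight vary. Let $\bM$ be the module of Coleman families through the refinements of $f$. There is a unique $\bM$-valued meromorphic function $\bL(w,\sigma)$ near $(2r,0)$ with the following property. Let $w$ be a large integer, let $0<2\sigma\le w-2r$, and suppose that $w-2r$ and $\sigma$ are sufficiently divisible. Put $a=w/2-k-1+\sigma$ and $b=w/2-k-1-\sigma$. Then
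\begin{equation}\label{interp}
\bL(w,\sigma)=p^{(b-t)\ord_p\Delta}\sum_{g_{\alpha'}}\frac{\cE_a(\alpha')\,\cE_b(\alpha')}{(1-p^{w-2}/\alpha'^2)(1-p^{w-1}/\alpha'^2)}\,L^{\rm alg}(g,\sigma)\,g_{\alpha'},
\end{equation}
where $g_{\alpha'}$ runs over the $p$-stabilized newforms in the weight $w$ fiber of $\bM$. Up to normalization, $\bL$ is the germ of the $p$-adic Rankin--Selberg $L$-function of \cite{Urb,AI,Loe,GPR}, and $\sigma$ is the cyclotomic variable. We construct it for all $p$ in Sections \ref{pL} and \ref{fourier}.

The fiber of $\bM$ at $w=2r$ maps onto $\HH$, by taking the de Rham class of an overconvergent form. The central derivative $\partial_\sigma\bL(w,0)$ is regular at $w=2r$, and so it defines a vector $\bL'(f,\chi)\in\HH$. If $\alpha$ is not $\theta$-critical, then the $\alpha$-component of $\bL$ is itself regular, and we define $L_{p,\alpha}(f,\chi,\sigma)$ by
\[
S(\alpha)\,\bL(2r,\sigma)\equiv L_{p,\alpha}(f,\chi,\sigma)\,\omega_f\pmod{W_\alpha}.
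\]
Our main result is the following.

\begin{theorem}\label{main}
Let $p$ be any prime with $p^2\nmid N$, and let $\alpha$ be any refinement of $f$ that is not $\theta$-critical. Then
\[
L_{p,\alpha}'(f,\chi,0)=\prod_{\fp\mid p}\left(1-\frac{\chi(\fp)\Nm(\fp)^{r-k-1}}{\alpha^{\deg\fp}}\right)^{d}\frac{h\,\langle z_{f,\chi},z_{f,\bar\chi}\rangle_\alpha}{u^2(4|D|)^{r-k-1}} .
\]
\end{theorem}

It is the reduction modulo $W_\alpha$ of a formula in which no refinement is excluded.

\begin{theorem}\label{vector}
For any prime $p$ with $p^2\nmid N$, we have
\[
S(U)\,\bL'(f,\chi)=\frac{h}{u^2(4|D|)^{r-k-1}}\;\cE_t(U)^d\,\bh(z_{f,\chi},z_{f,\bar\chi})\qquad\text{in }\HH .
\]
\end{theorem}

\begin{remark}
For split $p\nmid 2N$ and a unit root $\alpha$, Theorem \ref{main} is \cite[Theorem 1]{Shn}, up to a sign which depends on conventions. We treat only the cyclotomic direction, since both sides of that theorem vanish in the anticyclotomic one.
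\end{remark}

\begin{remark}
The Euler factor vanishes only when $p\,\|\,N$, $k=0$ and $\chi(\fp)p^{r-1}=\alpha$. In this \emph{exceptional case} the theorems say that the derivative is zero, and we do not compute higher derivatives. We prove nothing for $p^2\mid N$, where $a_p=0$ and $f$ has no refinement.
\end{remark}

\subsection{Applications}
Let $\log_\tau$ be the Bloch--Kato logarithm at an embedding $\tau:H\to\Qb$, and let $[\,,]$ be the Poincar\'e pairing. By \eqref{hformula} below, the image of $\bh(z_{f,\chi},z_{f,\bar\chi})$ in $\DD/\Qb\omega_f$ is, up to a universal sign,
\[
\mathscr P=\sum_\tau\,[\omega_f,\log_\tau z_{f,\bar\chi}]\cdot\log_\tau z_{f,\chi}.
\]
Thus Theorem \ref{vector} has the following consequences.

\begin{corollary}
\begin{enumerate}
\item If $\bL'(f,\chi)\ne0$, then $z_{f,\chi}$ and $z_{f,\bar\chi}$ are non-zero.
\item If $p\nmid N$ and $\mathscr P\neq0$, then $\bL'(f,\chi)\neq0$.
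\item If $\alpha$ is $\theta$-critical, then modulo $W_\alpha$ we have
\[
S(\alpha)\,\bL'(f,\chi)\equiv\pm\,\cE_t(\alpha)^2\,\frac{h\,\mathscr P}{u^2(4|D|)^{r-k-1}}.
\]
\end{enumerate}
\end{corollary}

\subsection{Related work}
The first $p$-adic Gross--Zagier formula is due to Perrin-Riou \cite{PR}. For ordinary forms, Disegni \cite{Dis1,Dis2} has treated all weights and non-split primes, over totally real fields. Kobayashi \cite{Kob} proved the formula in weight two at split supersingular primes, and he has announced a version in higher weight. B\"uy\"ukboduk, Pollack and Sasaki \cite{BPS} pass from that version to refinements of critical slope which are not $\theta$-critical.

The closest result to ours is that of B\"uy\"ukboduk and Neamti \cite{BN}. They allow non-ordinary forms of higher weight and generalized Heegner cycles. They assume that $p>3$ is split and prime to $h$, that the slope is not critical, and that the Galois image is big. Their formula holds up to a constant, which they show to be $1$ under a non-vanishing hypothesis. Theorem \ref{main} needs none of these conditions. We know of no earlier formula for non-ordinary forms of higher weight at inert or ramified primes, or for $\theta$-critical refinements.

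Several of our tools have precedents. Vector-valued heights go back to Perrin-Riou \cite{PR2}. Changing the direction of differentiation to obtain a better kernel is an idea of Kobayashi \cite{Kob}, and the overconvergence of such derivatives is exploited in \cite{DPV}. Our interpolation of the Maass--Shimura operator is an elementary case of \cite{AI,GPR}. Local heights at $p$ are related to $p$-adic integrals by Besser \cite{Bes} for divisors, and by Bordignon and Hassan \cite{BH} for Heegner cycles on $p$-adically uniformized Shimura curves.

\subsection{Proof outline}
As in \cite{GZ}, we compare an analytic kernel with a generating series of heights. Sections \ref{pL} and \ref{fourier} show that $\bL'(f,\chi)$ is the class of an explicit overconvergent form $G$. Section \ref{cycles} sets up the heights, and Section \ref{away} matches the coefficients of $G$ with the local heights away from $p$. Section \ref{ordlocus} compares the Frobenius structure on de Rham cohomology with overconvergent forms. The theorems are proved in Section \ref{proof}, granting a description of the local heights at $p$ which occupies Section \ref{atp}.

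That description is the new ingredient. The earlier proofs by comparison of kernels show by an estimate that the local heights at $p$ against $T_{p^n}$-translates tend to $0$ fast enough. We compute them exactly. The first cycle gives a meromorphic modular form $g$ of weight $2r$, which is overconvergent once an Euler factor is applied. After applying a polynomial in $U_p$, the local height against the $T_m$-translate of the second cycle becomes a fixed continuous functional evaluated on $T_mg$. The contribution of $p$ is therefore governed by the de Rham class of $g$, which lies in $W$ by construction. The size of $\alpha$ plays no role.

\section{Constructing the $p$-adic $L$-function}\label{pL}

\subsection{Overconvergent forms}
We use Coleman's theory \cite{Col1,Col2}, over a large finite extension of $\Q_p$. Let $w_0=p-1$ if $p\ge5$ and $w_0=4$ otherwise, and let $\sA\equiv1\pmod{2p}$ be the level one Eisenstein series of weight $w_0$. For small $\eta\ge0$, let $Z(\eta)$ be the component containing $\infty$ of the locus $|\sA|\ge p^{-\eta}$ in $X_0(N_0p)$, and put $Z=Z(0)$. Let $M_w(\eta)$ be the space of weight $w$ forms on $Z(\eta)$, with norm
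\[
\|g\|_\eta=\sup_{Z(\eta)}|g^{w_0}/\sA^w|^{1/w_0},
\]
and let $M_w^\dagger=\bigcup_{\eta>0}M_w(\eta)$. The norm $\|\cdot\|_0$ is the $q$-expansion norm. Since $Z(\eta)-Z$ is a union of annuli, $\log\|g\|_\eta$ is a convex function of $\eta$.

A family over a small disc $\cU$ around $w=2r$ is the product of $\sA^{(w-2r)/w_0}$ with an element of $M_{2r}(\eta)\hat\otimes\cO(\cU)$. We shrink $\cU$ and $\eta$ when necessary. We write $\theta=q\,d/dq$, $U=U_p$ and $\sV g=g(q^p)$. On overconvergent forms, $T_{p^i}$ means $U^i$.

Let $M_f\subset M_{2r}^\dagger$ be the finite-dimensional space on which $\Pi(U)$ and all $T_\ell-a_\ell$, $\ell\nmid Np$, are nilpotent. The Hecke-equivariant projector $e$ onto $M_f$ extends to families. Its image there is a finite free $\cO(\cU)$-module $\bM$ with fiber $M_f$ at $2r$. Since $U$ is invertible on $\bM$, we have $e\sV=U^{-1}e$. Let $\TT$ be the algebra generated by all the $T_m$ on $M_f$. The pairing $a_1(Tg)$ identifies $M_f$ with the dual of $\TT$.

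\begin{lemma}\label{hecke}
\begin{enumerate}
\item For large $w$ with $w-2r$ sufficiently divisible, the fiber of $\bM$ at $w$ has a basis of $p$-stabilizations of newforms of level $N_0$.
\item Let $\Sigma$ be a finite set of primes other than $p$. The $T_m$ with $m$ prime to $\Sigma$ span $\TT$, and $e$ is a norm limit of linear combinations of these $T_m$ on $M_{2r}(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $w$ the slopes are less than $(w-2)/2$, so the fiber consists of classical $p$-old forms whose Hecke polynomials have distinct roots. Suppose that an Eisenstein series or a form of smaller tame level occurred for infinitely many $w$. Then a whole branch of the eigencurve would be of this kind, and it would contain a point carrying the Galois representation of $f$. That representation is irreducible of tame conductor $N_0$ \cite{Car}, and the conductor does not grow under specialization. This proves (1).

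By (1), identities in the Hecke algebra of $\bM$ can be checked in large weight. The $\cO(\cU)$-span of the $T_m$ with $m$ prime to $\Sigma$ is a closed subalgebra. By Chebotarev's theorem it contains all values of the Galois pseudocharacter $\operatorname{tr}$. For $\ell\neq p$, the operator $T_\ell$ equals $\operatorname{tr}(\mathrm{Frob}_\ell)$, $\operatorname{tr}(\mathrm{Frob}_\ell)/(1+\ell)$ or $0$, according as $\ord_\ell N_0$ is $0$, $1$ or larger. So the subalgebra is everything. Finally, the Riesz projector of $U$ for the roots of $\Pi$ is a limit of polynomials in $U$. On its finite-dimensional image, $e$ is a polynomial in the $T_\ell$ with $\ell\notin\Sigma$, by Chebotarev's theorem again.
\end{proof}

\subsection{Nearly overconvergent forms}
Let $\sY=-1/(4\pi\operatorname{Im}z)$, regarded as a variable of weight $2$. The Maass--Shimura operator is the derivation with $\delta g=\theta g+w\sY g$ in weight $w$ and $\delta\sY=\sY^2$. We have $U(g\sY^i)=p^iU(g)\sY^i$ and $U\delta=p\,\delta U$. Put
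\[
\sP=\frac{\delta\sA}{w_0\sA}=\sY+\frac{\theta\sA}{w_0\sA}.
\]
The last term has integral $q$-expansion. Nearly overconvergent forms are polynomials in $\sP$ with overconvergent coefficients. For $g$ of weight $w'$,
\begin{equation}\label{delta}
\delta(g\sP^i)=(w'+i)\,g\sP^{i+1}+(\partial g)\sP^i+i\,g\,\mathsf Q\,\sP^{i-1}.
\end{equation}
Here $\mathsf Q=\delta\sP-\sP^2$ is overconvergent, and $\partial=\delta-w'\sP$ preserves overconvergent forms. As $\partial\sA=0$, the operator $\partial$ is bounded on $M_{w'}(\eta)$ uniformly in $w'$. For the same kind of reason $U$ is uniformly bounded, because $U(g\sA^l)=\sA^lU(g(\sA/\sV\sA)^l)$ and $|\sA/\sV\sA|=1$ on $Z(\eta)$.

Fix $\rho>1$. Let $\cN$ be the Banach module of series $\sum g_i\sP^i$, where $g_i$ is a family of weight $w-2i$ and $\|g_i\|_\eta\rho^i\to0$. By \eqref{delta}, after inverting $\prod_{i=1}^{l}(w-i-1)$, there is a unique projection $\Hol$ from the polynomials of degree $\le l$ to those of degree $0$ that kills the image of $\delta$. It commutes with $U$, and on classical forms it is holomorphic projection.

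\begin{lemma}\label{hol}
For $\eta$ small in terms of $\rho$, the map $e\Hol$ extends to a continuous $U$-equivariant map $\cN\to(w-2r)^{-1}\bM$. Its residue at $w=2r$ takes values in $e\,\theta^{2r-1}M^\dagger_{2-2r}$. At an integer weight $w>2r$ it agrees with $e\Hol$ on polynomials of degree $<w/2$.
\end{lemma}

\begin{proof}
The form $\mathsf R=\sP-p\sV\sP$ is overconvergent of weight $2$, with $\|\mathsf R\|_0\le1$. So $\|\mathsf R\|_\eta\le\rho$ for small $\eta$. The formula
\[
U(g\sP^l)=\sum_i\binom li p^i\,U(g\mathsf R^{l-i})\,\sP^i
\]
shows that $U$ acts on $\cN$, with norm $O(p^{-l})$ on the quotient by the polynomials of degree $\le l$. Choose $l\ge2r-1$ for which this norm is less than $\|U^{-1}|_\bM\|^{-1}$, and let $\pi_l$ be truncation in degree $\le l$. Shrink $\cU$ so that $w-i-1$ is a unit for $i\le l$, $i\ne2r-1$. Then
\[
\lim_{n\to\infty}U^{-n}\,e\Hol(\pi_lU^ng)
\]
converges geometrically and is the required extension. The same limit computes any continuous $U$-equivariant extension, which gives the last assertion.

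The pole arises only when $g\sP^{2r-1}$ is reduced, with $g$ of weight $w-4r+2$. At $w=2r$ the form $\delta^{2r-2}g$ has leading term a non-zero multiple of $g\sP^{2r-2}$, and $\delta^{2r-1}g=\theta^{2r-1}g$. Hence the residue is a multiple of $e\,\theta^{2r-1}g$. These forms make up a $U$-stable subspace of $M_f$, which therefore also contains the residue of the limit.
\end{proof}

We denote $p$-depletion of a $q$-series by a superscript $\circ$. The next lemma uses the same norms at tame level prime-to-$p$ part of $N_0\Delta$, with nebentypus $\xi$.

\begin{lemma}\label{mahler}
Let $c=p^2w_0$. For $\rho$ close to $1$ and $\eta$ small, the function
\[
x\longmapsto F(x)=\sA^{-2cx/w_0}\,\delta^{t+cx}\Theta^\circ\qquad(x=0,1,2,\dots)
\]
extends to a function on a small disc around $0$ which is analytic for the norm $\max_i\|g_i\|_\eta\rho^i$.
\end{lemma}

\begin{proof}
With $b=t+cx$ we have
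\[
\delta^b\Theta^\circ=\sum_i\binom bi(b+2k)(b+2k-1)\cdots(b+2k-i+1)\,\sY^i\,\theta^{b-i}\Theta^\circ .
\]
As a polynomial in $(b-t)/p$, a product of $i$ consecutive factors $b+l$ is divisible by $p^{\lfloor i/p\rfloor}$, whereas $\ord_p i!\le2\lfloor i/p\rfloor$. So every coefficient of $F(x)$, in $q$ and $\sY$, is a power series in $px$ with integral coefficients. The same then holds in $q$ and $\sP$.

The $n$-th Mahler coefficient $F_n$ of $F$ is thus a polynomial in $\sP$ of degree $\le t+cn$, whose coefficients have $\|\cdot\|_0\le p^{-n}$. By \eqref{delta} they have $\|\cdot\|_{\eta_0}\le C^{n+1}$ for some fixed $\eta_0>0$ and $C$. By convexity, $F_n$ has norm $O(p^{-n/2})$ once $\eta$ is small and $\rho$ is close to $1$. Hence $\sum F_n\binom xn$ is analytic on a small disc.
\end{proof}

\subsection{The kernel}
Consider the Eisenstein series of weight $1+2\sigma$
\[
E_\sigma=\tfrac12L(-2\sigma,\xi)+\sum_{n\ge1}q^n\sum_{l\mid n}\xi(l)l^{2\sigma}.
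\]
Its depletion $E_\sigma^\circ$ is an overconvergent family for $\sigma$ near $0$; see \cite[Lemma 3.2]{Loe}. Let $\Tr$ be the trace to tame level $N_0$, and put $b=t+(w-2r)/2-\sigma$. By Lemma \ref{mahler},
\[
\cK(w,\sigma)=\bigl(\chi(\fp)^{-1}p^{-t}U\bigr)^{\ord_p\Delta}\,\Tr\bigl(\delta^b\Theta^\circ\cdot E_\sigma^\circ(N_0z)\bigr)
\]
is an analytic function of $\sigma$ with values in $\cN$. Here $\fp$ is the prime above $p$ when $p\mid\Delta$.

\begin{definition}
The $p$-adic $L$-function is $\bL(w,\sigma)=e\Hol\cK(w,\sigma)$, in the sense of Lemma \ref{hol}.
\end{definition}

\section{Fourier expansion of the $p$-adic $L$-function}\label{fourier}

Let $a=b+2\sigma$, so that $w=a+b+2k+2$. All sums over $(j,n)$ run over positive solutions of $j+nN_0=m\Delta$. With $(\,,)_\ell$ the Hilbert symbol, define
\begin{align*}
s_\sigma(j,n)&=\prod_{\ell\nmid\Delta}\ \sum_{i=0}^{\ord_\ell n}\xi(\ell)^i\ell^{2\sigma i}\ \cdot\prod_{\ell\mid(n,\Delta)}\Bigl(1+(-jnN_0,D)_\ell\,\ell^{2\sigma\ord_\ell n}\Bigr),\\
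R_{a,b}(X,Y)&=\sum_{i=0}^b(-1)^i\binom{b+2k}i\binom a{b-i}X^{b-i}Y^i,\\
\kappa(j,n)&=D^{-k}\binom{w-2}b^{-1}r_\chi(j)\,s_\sigma(j,n)\,R_{a,b}\Bigl(\frac j\Delta,\frac{nN_0}\Delta\Bigr).
\end{align*}
Suppose that $j$ is the norm of an ideal. Then the factor at $\ell$ of $s_0(j,n)$ vanishes exactly when $(-jnN_0,D)_\ell=-1$. The symbol at $\infty$ is $-1$, so the product formula gives
\begin{equation}\label{szero}
s_0(j,n)=0 .
\end{equation}

\begin{proposition}\label{trace}
Let $\sigma\ge1$ and $b\ge0$ be integers. Let $\cK^{\rm cl}$ be the holomorphic projection of the trace of $\delta^b\Theta\cdot E_\sigma(N_0z)$ from level $N_0\Delta$ to level $N_0$.
\begin{enumerate}
\item The coefficient in $\cK^{\rm cl}$ of a newform $g$ of level $N_0$ is $L^{\rm alg}(g,\sigma)$.
\item The difference $\cK^{\rm cl}-\sum\kappa(j,n)q^m$ is killed by a polynomial in $U$ whose non-zero roots have complex absolute value in $p^{\mathbb Z}$.
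\item At the points of \eqref{interp}, $\Hol\cK(w,\sigma)=p^{(b-t)\ord_p\Delta}\sum_{p\nmid jn}\kappa(j,n)q^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are the computations of \cite[IV.1--3]{GZ} and \cite[\S\S2--3]{Shn}; we record the constants. With $l=2\sigma+1$,
\[
E_\sigma=\frac{(-1)^\sigma\Delta^{l-1/2}\Gamma(l)}{(2\pi)^l}\cdot\frac12\sum_{\Delta\mid c',\ d'}\frac{\xi(d')}{(c'z+d')^l}.
\]
Up to terms whose traces are old, $E_\sigma(N_0z)$ is the same sum over $N_0\Delta\mid c'$ and $(d',N_0)=1$. Unfolding the latter sum against $\bar g\,\delta^b\Theta$ gives
\[
(4\pi)^{1-w}\,\Gamma(s)\,\Gamma(l+b)\,\Gamma(l)^{-1}L(g,\chi,s),\qquad s=w-1-b.
\]
Since $l+b=s-2k$, this is (1).

The form $\binom{w-2}b\Hol(\delta^b\Theta\cdot E)$ is the Rankin--Cohen bracket, whose symbol is $R_{a,b}$. The trace is $\prod_{\ell\mid\Delta}(1+\ell^{1-w/2}U_\ell W_\ell)$, with $W_\ell$ the Atkin--Lehner operator. On a primitive form of weight $w'$, level $\Delta$ and character $\xi$, the operator $W_\ell$ multiplies the $n$-th coefficient by
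\[
\mathfrak g_\ell\,\ell^{w'/2-1}a_\ell^{-1}\cdot(n,D)_\ell\,(\ell^{w'-1}/a_\ell^2)^{\ord_\ell n},
\]
where $\mathfrak g_\ell^2=(-1,D)_\ell\,\ell$ \cite{AL}. We have $a_\ell(E_\sigma)=1$ and $a_\ell(\Theta)=\chi(\fl)$, where $\fl^2=(\ell)$. Write the identity as $U_\ell$ composed with $q\mapsto q^\ell$. Then the prime $\ell$ multiplies the term $(j,n)$ by
\[
\chi(\fl)^{-1}\ell^{-b}\bigl(1_{\ell\mid n}+(-jnN_0,D)_\ell\,\ell^{2\sigma\ord_\ell n}\bigr).
\]
If $\ell\nmid n$, then $j\equiv-nN_0\pmod\ell$ and the bracket is $1$. As $\prod\chi(\fl)=D^k$, we obtain $\kappa(j,n)$. The terms with $jn=0$ form finitely many series, each obtained from a form $\theta^b\Theta$ or $\theta^b(E_\sigma|\prod W_\ell)$ by operators $U_\ell$ and a dilation prime to $p$. These are killed by polynomials as in (2). The same computation at the primes $\ell\ne p$, applied to the depleted forms, gives (3).
\end{proof}

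Let $\kappa'(j,n)$ be $\kappa(j,n)$ for $a=b=t$, with $s_\sigma$ replaced by its formal derivative $s'$ at $\sigma=0$. Here $\ell^\sigma$ has derivative $\log_p\ell$, and $\log_pp=0$. The next lemma is a uniform version of the operator identities in \cite{PR,Nek,Shn}.

\begin{lemma}\label{euler}
We have
\[
U^5\cE_a(U)\cE_b(U)\sum\kappa(j,n)q^m=U^5(1-p^{w-2}U^{-2})\sum_{p\nmid jn}\kappa(j,n)q^m .
\]
The same holds for $\kappa'$, with $a=b=t$ and $w=2r$.
\end{lemma}

\begin{proof}
Every solution $(j,n,m)$ is $p^i$ times a unique solution not divisible by $p$. Such a primitive solution has $p\nmid jn$ or $p\nmid m$. Since $U^5\sV^iq^m=0$ for $i\le4$ and $p\nmid m$, it suffices to check, for primitive solutions, that
\[
\cE_a(1/X)\,\cE_b(1/X)\sum_{i\ge0}\kappa(p^ij,p^in)X^i
\]
is a polynomial of degree at most $4$, equal to $(1-p^{w-2}X^2)\kappa(j,n)$ if $p\nmid jn$.

Suppose $p\nmid\Delta$. Up to a constant, $\kappa(p^ij,p^in)$ is the product of $r_\chi(p^{i+\ord_pj})$ and $p^{ib}\sum_{l=0}^{i+\ord_pn}(\xi(p)p^{2\sigma})^l$. Both sequences satisfy recurrences of order two, and the claim is the usual local Rankin--Selberg identity. Suppose $p\mid\Delta$. Up to a constant, the term is $(\chi(\fp)p^b)^i(1\pm p^{2\sigma(i+\ord_pn)})$, except that the last factor is $1$ when $i+\ord_pn=0$. The sign is $+$ if $p\nmid jn$. Summing the two geometric series proves the claim. For $\kappa'$ the argument is the same, with $p^{2\sigma}$ replaced by $1$.
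\end{proof}

\begin{theorem}
The function $\bL$ satisfies \eqref{interp}.
\end{theorem}

\begin{proof}
Apply to Lemma \ref{euler} the polynomial in Proposition \ref{trace}(2). It is invertible on the weight $w$ fiber of $\bM$, since $|\alpha'|=p^{(w-1)/2}$. Now apply $e$, and use Proposition \ref{trace} and Lemmas \ref{hecke}(1) and \ref{hol}. The remaining factor comes from the fact that the coefficient of $g_{\alpha'}$ in $g$ is $(1-p^{w-1}/\alpha'^2)^{-1}$.
\end{proof}

The points of \eqref{interp} are Zariski dense, so that formula determines $\bL$. We write $[g]$ for the class of $g\in M_{2r}^\dagger$ modulo $\theta^{2r-1}M_{2-2r}^\dagger$. Proposition \ref{HH} below identifies $[M_f]$ with $\HH$.

\begin{proposition}\label{deriv}
The series $G=\sum_{p\nmid jn}\kappa'(j,n)q^m$ lies in $M_{2r}^\dagger$. The function $\partial_\sigma\bL(w,0)$ is regular at $w=2r$, and the class of its value is $\bL'(f,\chi)=[eG]$.
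\end{proposition}

\begin{proof}
For fixed $b$, the coefficients on both sides of Proposition \ref{trace}(3) are analytic in $\sigma$. So the identity holds at $\sigma=0$, and \eqref{szero} gives $\bL(w,0)=0$. On the line $b=t$, that is $w=2r+2\sigma$, the kernel has degree at most $t<2r-1$. Hence $\Hol\cK$ is there a family of overconvergent forms with no pole. It vanishes at $\sigma=0$, and its quotient by $\sigma$ specializes to $G$. Thus $G$ is overconvergent.

Choose a basis of $\bM$ and write $\bL=\sigma B(w,\sigma)/(w-2r)$ with $B$ analytic. By Lemma \ref{hol}, $[B(2r,\sigma)]=0$. On the line above, $B(2r+2\sigma,\sigma)=2\sigma\,eG+O(\sigma^2)$. Therefore $B(2r,0)=0$ and $[\partial_wB(2r,0)]=[eG]$. As $\partial_\sigma\bL(w,0)=B(w,0)/(w-2r)$, the proposition follows.
\end{proof}

\section{Generalized Heegner cycles}\label{cycles}

Put $X=X_0(N)$, and let $\jmath:Y=Y_0(N)\to X$ be the inclusion. We treat modular curves as stacks. This means that local systems, residue discs and intersection numbers are read on a Galois cover with auxiliary level prime to the residue characteristic. Pairings are divided by the degree of the corresponding map of coarse curves.

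\subsection{Tate cycles}
Let $\cL$ be the local system on $Y$ with fibers $\Sym^{2r-2}(V_pE)(1-r)\otimes\Qb$. The Weil pairing induces a symmetric pairing $(\,,)$ on it. An isogeny $\psi$ induces a map $\psi_*$ on fibers, which multiplies this pairing by $(\deg\psi)^{2r-2}$.

Fix an elliptic curve $A/H$ with complex multiplication by $\cO_K$, and an ideal $\fn$ with $\cO_K/\fn\cong\mathbb Z/N$. Choose a symplectic basis $\mathsf e_1,\mathsf e_2$ of $V_pA\otimes\Qb$ on which $\gamma\in\cO_K$ acts by $\gamma$ and $\bar\gamma$. Set
\[
\sv^+=(2\sqrt D\,\mathsf e_1\mathsf e_2)^t\,\mathsf e_1^{2k},\qquad \sv^-=(2\sqrt D\,\mathsf e_1\mathsf e_2)^t\,\mathsf e_2^{2k},\qquad\text{so that}\quad(\sv^+,\sv^-)=(4\Delta)^t\binom{2r-2}t^{-1}.
\]
The Galois group of $H$ acts on $\sv^\pm$ through $\nu^{\pm1}$, where $\nu$ is a character of weight $0$ with Hodge--Tate weights $\pm k$. Put $\cL^\pm=\cL\otimes\nu^{\mp1}$.

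Following \cite{Nek}, a \emph{Tate cycle} is a Galois-invariant finite sum of triples $(E,C,\sv)$, with $\sv$ in the fiber of $\cL^\pm$ at $(E,C)$. Hecke operators act by
\[
T_m(E,C,\sv)=\sum_\psi(E',\psi C,\psi_*\sv),
\]
where $\psi:E\to E'$ runs over the degree $m$ quotients that are injective on $C$. For an ideal $\fa$, let $\psi_\fa:A\to A_\fa=A/A[\fa]$, and put
\[
x_\fa^\pm=\bigl(A_\fa,\,A_\fa[\fn],\,\Nm(\fa)^{-t}\psi_{\fa*}\sv^\pm\bigr),\qquad x_\chi=\sum_{[\fa]}\chi(\fa)^{-1}x_\fa^+,\qquad x_{\bar\chi}=\sum_{[\fa]}\bar\chi(\fa)^{-1}x_\fa^- .
\]
Each summand depends only on the ideal class. Up to sign, the $x^\pm_\fa$ are the classes of the generalized Heegner cycles of \cite[\S4]{Shn} in their fibers.

Let $V^\pm=H^1(\bar X,\jmath_*\cL^\pm)(1)$. For a Tate cycle $x$ of $\cL^\pm$ with support $|x|$, pulling back the Gysin sequence of $X-|x|$ gives an extension $\mathsf E_x$ of $\Qb$ by $V^\pm$. This is its Abel--Jacobi class. The classes $z_{f,\chi}$ and $z_{f,\bar\chi}$ are the $f$-components of the classes of $h^{-1}x_\chi$ and $h^{-1}x_{\bar\chi}$.

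\subsection{Heights}\label{heights}
We recall the construction of \cite{Nekht} and \cite[II.1--2]{Nek}. Let $\ell_H$ be the cyclotomic logarithm of $H$. Its local components are $\ell_v=\log_p\circ\Nm_{H_v/\Q_p}$ for $v\mid p$, and $\ell_v=-\log_p(\Nm v)\ord_v$ for $v\nmid p$.

Let $x$ and $y$ be Tate cycles of $\cL^+$ and $\cL^-$ with disjoint supports. They cut out a subquotient $\mathsf E_{x,y}$ of
\[
H^1(\bar X-|x|,|y|;\jmath_*\cL^+)(1),
\]
with graded pieces $\Qb$, $V^+$ and $\Qb(1)$. The height $\langle x,y\rangle$ is a sum over finite places of local heights of this mixed extension. These are normalized so that twisting $\mathsf E_{x,y}$ by the Kummer class of $\beta\in H_v^\times$ adds $\ell_v(\beta)$. The sum is bilinear and depends only on the Abel--Jacobi classes. The local terms are defined as follows, using that the Weil--Deligne representation of $V^\pm$ is pure of weight $-1$ at every finite place \cite{Car,Sai}.

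Suppose $v\nmid p$. Purity gives $H^*(H_v,V^+)=0$. So there is a unique class $\tilde x\in H^1(X_{H_v}-|x|,\jmath_*\cL^+(1))$ with residue $x$. Restricting it to $|y|$ and pairing with $y$ gives $\tilde x(y)\in H^1(H_v,\Qb(1))$. Then $\langle x,y\rangle_v=\ell_v(\tilde x(y))$.

The contribution of $p$ is a sum over the embeddings $\tau:H\to\Qb$. Write $\mathsf D_\tau$ for the $\tau$-component of $D_\dR$. It carries a Hodge filtration and, through $D_{\rm pst}$ and the branch $\log_pp=0$, a Weil--Deligne representation. By purity, the groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ of Weil--Deligne representations vanish from $\Qb$ to $V^+$ and from $V^+$ to $\Qb(1)$. So there is a unique decomposition
\[
\mathsf D_\tau(\mathsf E_{x,y})=\mathsf D_\tau(V^+)\oplus\mathsf D_0
\]
compatible with the graded pieces, and Frobenius splits $\mathsf D_0$ as $\mathsf D_\tau(\Qb)\oplus\mathsf D_\tau(\Qb(1))$.

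A class $c\in\Fil^0\mathsf D_\tau(\mathsf E_x)$ lifts uniquely to $\Fil^0\mathsf D_\tau(\mathsf E_{x,y})$. Let $\Psi(c)$ be the component of this lift in $\mathsf D_\tau(V^+)$. Let $J_\tau(c,y)\in\Qb$ be its component in $\mathsf D_\tau(\Qb(1))$, with the sign prescribed above.

Let $\cH$ be the bundle with fibers $\Sym^{2r-2}H^1_\dR(E)$ and its Gauss--Manin connection. A basis of $\mathsf D_\tau(\nu)$ identifies $\mathsf D_\tau(V^\pm)$ with the parabolic de Rham cohomology of $\cH$. Under this identification $\Fil^0$ is $\Fil^{r\pm k}$ or $\Fil^{r\mp k}$, which is the space of cusp forms. The same basis lets us regard Tate cycles as cycles with coefficients in $\cH$. Extend $W\subset\DD$ to a complement of the cusp forms, by adding a complement in the part orthogonal to $f$. There is a unique $c_\tau\in\Fil^0\mathsf D_\tau(\mathsf E_x)$ which lifts $1$ and has $\Psi(c_\tau)$ in this complement. Then
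\[
\sum_{v\mid p}\langle x,y\rangle_v=\sum_\tau J_\tau(c_\tau,y).
\]

Let $\Psi_\tau\in W$ be the $f$-component of $\Psi(c_\tau)$, and put $l_\tau=J_\tau(\omega_f,y)$. Let $x_f,y_f$ be the $f$-components of the Abel--Jacobi classes. Up to sign, $\Psi_\tau$ represents $\log_\tau x_f$, and $l_\tau$ is $[\omega_f,\log_\tau y_f]$. Set
\begin{equation}\label{hformula}
\bh(x_f,y_f)=\langle x_f,y_f\rangle_W\,\omega_f-\sum_\tau l_\tau\Psi_\tau .
\end{equation}
A change of $W$ adds some multiple $s_\tau\omega_f$ to both $c_\tau$ and $\Psi_\tau$, and adds $\sum s_\tau l_\tau$ to the height. So \eqref{hformula} is independent of $W$, and it satisfies \eqref{vech}.

\section{Local $p$-adic heights at primes away from $p$}\label{away}

Since $f\otimes\xi\ne f$, infinitely many inert primes $\ell$ have $a_\ell\neq0$. Let $m_0$ be the product of two of them, both prime to $Np$. Call $m$ \emph{good} if it is prime to $N_0m_0$; it may be divisible by $p$. For good $m$, no ideal of $K$ has norm $m_0m$. So $x_\chi$ and $T_{m_0m}x_{\bar\chi}$ have disjoint supports.

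\begin{lemma}\label{intersect}
Let $v\nmid p$, and let $\cO$ be the completed strict henselization of $\cO_H$ at $v$, with uniformizer $\varpi$. For good $m$, and $x_\fa^+$, $x_\fb^-$ with vectors $\sv_\fa^+$, $\sv_\fb^-$, we have
\[
\langle x_\fa^+,T_{m_0m}x_\fb^-\rangle_v=-\log_p(\Nm v)\cdot\frac12\sum_{i\ge1}\sum_\psi(\sv_\fa^+,\psi_*\sv_\fb^-).
\]
Here $\psi:A_\fb\to A_\fa$ runs over the isogenies of degree $m_0m$ over $\cO/\varpi^i$ that map $A_\fb[\fn]$ isomorphically to $A_\fa[\fn]$.
\end{lemma}

\begin{proof}
This is \cite[II.2.16, II.4]{Nek} and \cite[\S5]{Shn}. We recall why no hypothesis on $p$ is needed. Enlarge $H_v$ so that $\nu$ is unramified, and let $\mathscr X$ be the base change of the Katz--Mazur model. On the geometric special fiber, $H^1$ of $\jmath_*\cL^+(1)$ has weights $\le-1$ by Deligne's theorem. Also $H^2=0$ there, since the monodromy on each component is Zariski dense in $\mathrm{SL}_2$. Hence $H^2(\mathscr X,\jmath_*\cL^+(1))=0$, and $\tilde x$ extends to the complement of the closure of $|x|$, with that closure as residue. So the valuation of $\tilde x(y)$ is the intersection multiplicity of the closures, weighted by the pairing of the vectors. The multiplicities are given by the count of isogenies in \cite[III.4]{GZ}.
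\end{proof}

We now define a $q$-series $C$. If $p\nmid N$, let $C=\sum\kappa'(j,n)q^m$. If $p\,\|\,N$, let $\fp$ be the prime above $p$ dividing $\fn$, and make two changes in $\kappa'$. First, restrict the sum $r_\chi(j)=\sum_{\Nm\fc=j}\bar\chi(\fc)$ to the ideals $\fc$ prime to $\fp$. Second, replace the factor $\ord_pn+1$ of $s'(j,n)$ by $\ord_pn$.

\begin{proposition}\label{awayprop}
For good $m$,
\[
\sum_{v\nmid p}\langle x_\chi,T_{m_0m}x_{\bar\chi}\rangle_v=hu^2(4\Delta)^t\,a_{m_0m}(C).
\]
\end{proposition}

\begin{proof}
Let $\psi$ be a degree $m_0m$ isogeny over $\cO/\varpi^i$ that maps $A_\fb[\fn]$ into $A_\fa[\fn]$. Write $\psi=\psi_\fa(\gamma+\gamma')\psi_\fb^{-1}$, with $\gamma\in K$ and $\gamma'$ antilinear. Then $\gamma'\ne0$, since $m_0m$ is not a norm. Also $\gamma\ne0$, since otherwise the endomorphism algebra of the reduction would ramify at both primes dividing $m_0$.

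We use the following count from \cite[III.7--9]{GZ}, where $\fd=(\sqrt D)$. The ideal $\fc=\gamma\fd\fa\fb^{-1}$ is integral. The linear and antilinear parts of $\psi$ have degrees $j/\Delta$ and $n'N/\Delta$, where $j=\Nm\fc$ and $j+n'N=m_0m\Delta$. For each integral ideal $\fc$ in the class of $\fd\fa\fb^{-1}$ satisfying this equation with $n'>0$,
\[
\sum_{v}\log(\Nm v)\cdot\frac12\sum_{i\ge1}\#\{\psi\text{ giving }\fc\}=-u^2\,\partial_\sigma s_\sigma(j,n')\big|_{\sigma=0},
\]
where $s_\sigma$ is formed with $N$ in place of $N_0$. In the notation of \cite{GZ}, the right side is $u^2\sigma_{\mathscr A}(n')$. This is an identity between rational combinations of logarithms of primes, so we may replace $\log$ by $\log_p$. That removes the places above $p$.

If $p\nmid N$, then $n'=n$ and $\psi$ is injective on $A_\fb[\fn]$. If $p\,\|\,N$, then $n=pn'$, and $\psi$ is injective on $A_\fb[\fn]$ exactly when $\fp\nmid\fc$. This accounts for the two changes in the definition of $C$.

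It remains to compute the weights. In the basis $\mathsf e_1,\mathsf e_2$, the map $\gamma$ is diagonal and $\gamma'$ is antidiagonal. Expanding $(\gamma+\gamma')_*\mathsf e_1^t\mathsf e_2^{t+2k}$ gives
\[
(\sv^+,(\gamma+\gamma')_*\sv^-)=(\sv^+,\sv^-)\,\bar\gamma^{2k}R_{t,t}(\deg\gamma,\deg\gamma').
\]
Now $\bar\chi(\fc)=\bar\gamma^{2k}D^k\Nm(\fa)^{2k}\chi(\fa)^{-1}\bar\chi(\fb)^{-1}$, so
\[
\chi(\fa)^{-1}\bar\chi(\fb)^{-1}(\sv_\fa^+,\psi_*\sv_\fb^-)=(4\Delta)^t\binom{2r-2}t^{-1}D^{-k}\bar\chi(\fc)\,R_{t,t}\Bigl(\frac j\Delta,\frac{nN_0}\Delta\Bigr).
\]
Each ideal class of $\fc$ arises from $h$ pairs $([\fa],[\fb])$. The result now follows from Lemma \ref{intersect}.
\end{proof}

\begin{proposition}\label{CG}
There are polynomials $P_1,P_2$ with $P_1(U)C=P_2(U)G$, such that $P_2(U)$ is invertible on $\HH$ and
\[
S(U)P_1(U)=\cE_t(U)^dP_2(U)\quad\text{on }\HH.
\]
In the exceptional case, $(X-\alpha)^2$ divides $P_1$.
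\end{proposition}

\begin{proof}
For $p\nmid N$, Lemma \ref{euler} allows us to take $P_1=X^5\cE_t(X)^2$ and $P_2=X^5S(X)$. Suppose $p\,\|\,N$, and put $c=\chi(\fp)p^t$. Scaling a primitive solution by $p^i$ gives a term of $C$ proportional to $(i+\ord_pn)c^i$. If $p\nmid jn$, this term is $ic^i\kappa'(j,n)$. Since $\sum ic^iX^i=cX/(1-cX)^2$, the proof of Lemma \ref{euler} applies with $P_1=X^5(1-c/X)^2$ and $P_2=cX^4$. Finally $c\bar c=\alpha^2$, so $(\alpha/c)(1-c/\alpha)^2=-\cE_t(\alpha)$.
\end{proof}

\section{Restriction to the ordinary locus}\label{ordlocus}

We need to know that restriction to an analytic open set respects Frobenius. We use three results on Hyodo--Kato cohomology, all functorial at the level of complexes.
\begin{itemize}
\item[(a)] Algebraic varieties over $\Qb$ have a Hyodo--Kato complex, with operators $\varphi$ and $\sN$, and a Hyodo--Kato isomorphism onto de Rham cohomology. Its cohomology is $D_{\rm pst}$ of \'etale cohomology, compatibly with the de Rham comparison \cite[\S3]{Bei}. This is compatible with correspondences and Gysin maps \cite{DN}.
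\item[(b)] Smooth dagger varieties over $\C_p$ also have a Hyodo--Kato complex and a Hyodo--Kato isomorphism \cite[Theorem 4.27]{CN}. The cohomology is finite-dimensional in the quasi-compact case.
\item[(c)] There is a natural quasi-isomorphism from the complex of a variety to that of its analytification. It respects $\varphi$, $\sN$, the Galois action and the Hyodo--Kato isomorphisms \cite[Theorem 5.3]{Shao}.
\end{itemize}

\begin{theorem}\label{kernel}
Let $Y'$ be a Zariski open subset of an open modular curve, $\mathcal A\subset Y'$ a quasi-compact dagger open subspace, and $T\subset\mathcal A$ a finite set. Suppose that all are defined over a finite extension $F/\Q_p$. Then the kernel of
\[
H^1_\dR(Y',T;\cH)\longrightarrow H^1_\dR(\mathcal A,T;\cH)
\]
is stable under $\sN$ and under the Weil group of $F$.
\end{theorem}

\begin{proof}
Let $\mathscr W\to Y'$ be the $(2r-2)$-fold fiber power of the universal elliptic curve. The map in question is the direct summand of
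\[
H^{2r-1}_\dR(\mathscr W,\mathscr W_T)\longrightarrow H^{2r-1}_\dR(\mathscr W_{\mathcal A},\mathscr W_T)
\]
cut out by Scholl's projector, which is a combination of automorphisms. Apply (a), (b) and (c) to the cones defining relative cohomology. They show that this map is obtained by extension of scalars from a map of $(\varphi,\sN)$-modules. Its kernel therefore comes from a $(\varphi,\sN)$-submodule. This submodule is Galois stable, because the de Rham kernel is defined over $F$.
\end{proof}

For a weight $2r$ form $g$, let $\omega_g$ be the associated section of $\Fil^{2r-2}\cH\otimes\Omega^1$. The map $g\mapsto\omega_g$ identifies $M_{2r}^\dagger/\theta^{2r-1}M_{2-2r}^\dagger$ with the overconvergent de Rham cohomology $H^1(Z)$ of $\cH$, with logarithmic poles at the cusps \cite{Col1}. This group injects into the cohomology of the complement in $Z$ of the cuspidal residue discs. Indeed, by $q$-expansions a primitive on the boundary annulus of such a disc extends over the disc. So Theorem \ref{kernel} applies to restriction to $H^1(Z)$.

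\begin{proposition}\label{HH}
Restriction induces a $U$-equivariant isomorphism $\HH\cong eH^1(Z)=[M_f]$, sending $\omega_f$ to $[f]$. If $\alpha$ is not $\theta$-critical, then the $\alpha$-component of $\bL$ is regular at $w=2r$.
\end{proposition}

\begin{proof}
By \cite{Col1} there is an exact sequence
\begin{equation}\label{gysin}
0\to H^1_\dR(Y_0(N_0),\cH)\to H^1(Z)\to\bigoplus_{\bar y\text{ supersingular}}\cH_{\bar y}\to0,
\end{equation}
and $U\varphi=p^{2r-1}$ on $H^1(Z)$. For the Hecke operators prime to $Np$, the last term is isomorphic to the $p$-new part of $S_{2r}(\Gamma_0(N_0p))$. This proves the first claim when $p\nmid N$.

If $p\,\|\,N$, the $f$-part of $H^1(Z)$ is a line. It is spanned by $[f]$, since $U$ has slope at least $2r-1$ on the image of $\theta^{2r-1}$. The kernel of $\DD\to H^1(Z)$ is then a line, stable under $\sN$ by Theorem \ref{kernel}. By \cite{Sai} the only such line is $\ker\sN=W_\alpha$.

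Since $M_f$ is dual to $\TT$, any non-zero submodule of its $\alpha$-component contains the $p$-stabilization $f_\alpha$. If $\alpha$ is not $\theta$-critical, then $[f_\alpha]\ne0$. In that case the $\alpha$-component of $e\,\theta^{2r-1}M^\dagger_{2-2r}$ is zero, and Lemma \ref{hol} shows that there is no pole.
\end{proof}

\begin{lemma}\label{separate}
Let $\Sigma$ be a finite subset of $Y_0(N_0p)$ disjoint from $Z$. Let $c\in H^1_\dR(Y_0(N_0p)-\Sigma,\cH)$ be an eigenvector of a Frobenius element $\Phi$, with an eigenvalue that does not occur on $\HH$. Then $e(c|_Z)=0$.
\end{lemma}

\begin{proof}
By \eqref{gysin}, $e$ acts on $H^1(Z)$ as a polynomial $T$ in the $T_\ell$, $\ell\nmid Np$. The class $Tc$ is an eigenvector with the same eigenvalue, and its poles are again outside $Z$. By Proposition \ref{HH}, $Tc|_Z=c'|_Z$ for some $c'\in\DD$. We may take $c'$ in the sum of the generalized eigenspaces for the eigenvalues occurring on $\HH$. Then $Tc-c'$ lies in the kernel of restriction. This kernel is $\Phi$-stable by Theorem \ref{kernel}, so it contains $Tc$.
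\end{proof}

\section{Proof of Theorems \ref{main} and \ref{vector}}\label{proof}

If $p$ splits in $K$, put $T_0=1$. Otherwise $p\nmid N$, and by strong multiplicity one there is a polynomial $T_0$ in the good $T_\ell$, $\ell\neq p$, which fixes $f$ and kills the last term of \eqref{gysin}. Set
\[
x=T_0x_\chi,\qquad y=T_{m_0}x_{\bar\chi}.
\]
Fix any line $W$ not containing $\omega_f$. Let $c_\tau$, $\Psi_\tau$ and $l_\tau$ be as in Section \ref{heights}, and for good $m$ put $\mathsf d^\tau_m=J_\tau(c_\tau,T_my)$. We let $U$ act on such sequences by $(U\mathsf d)_m=\mathsf d_{mp}$. The following result is proved in Section \ref{atp}.

\begin{proposition}\label{local}
Let $\eta>0$ be small. For each $\tau$ there are a form $g_\tau\in M_{2r}(\eta)$, a continuous linear functional $\Lambda_\tau$ on $M_{2r}(\eta)$, and polynomials $Q_\tau,Q_\tau'$ with the following properties.
\begin{enumerate}
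\item For good $m$, we have $\bigl(Q_\tau(U)Q'_\tau(U)\mathsf d^\tau\bigr)_m=\Lambda_\tau(T_mg_\tau)$.
\item For good $m$, we have $\Lambda_\tau(T_mf)=l_\tau\,a_m(Q_\tau(U)f)$.
\item Outside the exceptional case, $Q_\tau Q'_\tau$ is prime to $\Pi$ and $[eg_\tau]=Q_\tau'(U)\Psi_\tau$.
\item In the exceptional case, $Q_\tau Q'_\tau$ has at most a simple zero at $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{vector}]
The height depends only on Abel--Jacobi classes. So there is a cusp form $F\in S_{2r}(\Gamma_0(N))$ with $a_m(F)=\langle x,T_my\rangle$ for good $m$, and $eF=\langle x_f,y_f\rangle_Wf$. Define the overconvergent form
\[
B=P_1(U)F-hu^2(4\Delta)^t\,P_2(U)\,T_0T_{m_0}G .
\]
By the projection formula, $T_0$ is self-adjoint for the local heights away from $p$. So Propositions \ref{awayprop} and \ref{CG} give
\begin{equation}\label{Bcoef}
a_m(B)=\sum_\tau\bigl(P_1(U)\mathsf d^\tau\bigr)_m\qquad\text{for good }m.
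\end{equation}

Since $M_f$ is dual to $\TT$, there is $T_\tau\in\TT$ with $\Lambda_\tau(g)=a_1(T_\tau g)$ for all $g\in M_f$. By Proposition \ref{local}(2) and Lemma \ref{hecke}(2), $T_\tau f=l_\tau Q_\tau(U)f$. The annihilator of $f$ in $\TT$ is generated by $\Pi(U)$ and the $T_\ell-a_\ell$, $\ell\nmid Np$, and these kill $\HH$. Hence
\begin{equation}\label{Ttau}
T_\tau=l_\tau Q_\tau(U)\quad\text{on }\HH .
\end{equation}

Let $Q$ be a polynomial such that each $Q^\tau=QP_1/(Q_\tau Q'_\tau)$ is a polynomial. By \eqref{Bcoef} and Proposition \ref{local}(1),
\[
a_1\bigl(T\,Q(U)B\bigr)=\sum_\tau\Lambda_\tau\bigl(T\,Q^\tau(U)g_\tau\bigr)
\]
for every linear combination $T$ of good Hecke operators. Both sides are continuous in $T$, so by Lemma \ref{hecke}(2) we may replace $T$ by $Te$. It follows that
\begin{equation}\label{key}
Q(U)\,eB=\sum_\tau T_\tau\,Q^\tau(U)\,eg_\tau\qquad\text{in }M_f .
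\end{equation}

Suppose we are not in the exceptional case, and take $Q=\prod_\tau Q_\tau Q'_\tau$. Then $Q(U)$ is invertible on $\HH$. By \eqref{Ttau}, \eqref{key} and Proposition \ref{local}(3),
\[
[eB]=P_1(U)\sum_\tau l_\tau\Psi_\tau .
\]
We insert the definition of $B$ and use \eqref{hformula} and Proposition \ref{deriv}. This gives
\[
hu^2(4\Delta)^t\,a_{m_0}\,P_2(U)\,\bL'(f,\chi)=P_1(U)\,\bh(x_f,y_f)=h^2a_{m_0}\,P_1(U)\,\bh(z_{f,\chi},z_{f,\bar\chi}).
\]
Since $a_{m_0}\ne0$, Proposition \ref{CG} turns this into the stated formula.

In the exceptional case, $(X-\alpha)^2$ divides $P_1$. By Proposition \ref{local}(4) we can choose $Q$ with $Q(\alpha)\ne0$ and $Q^\tau(\alpha)=0$ for all $\tau$. Then \eqref{key} gives $[eB]=0$. As $P_1(U)eF=0$, we obtain $\bL'(f,\chi)=0$. The other side of the formula vanishes because $\cE_t(\alpha)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
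The operator $U$ acts on $\DD/W_\alpha$ as $\alpha$. Reduce Theorem \ref{vector} modulo $W_\alpha$, and use \eqref{vech} and the regularity in Proposition \ref{HH}.
\end{proof}

\section{Local $p$-adic heights at primes above $p$}\label{atp}

It remains to prove Proposition \ref{local}. We fix $\tau$, use it to view all cycles over $\Qb$ with coefficients in $\cH$, and drop it from the notation.

\subsection{Meromorphic modular forms}
Let $\Sigma$ be a finite set of points of an open modular curve $Y'$ with compactification $X'$, and let $1\le i\le2r-1$. On $X'-\Sigma$, consider $\Fil^i$ of the de Rham complex of $\cH$, with logarithmic poles at the cusps. By the Kodaira--Spencer isomorphism, the sheaf of weight $2r$ forms, placed in degree $1$, includes quasi-isomorphically into this complex. Together with the degeneration of the Hodge spectral sequence, this gives a canonical map
\[
\gamma:\Fil^1H^1_\dR(Y'-\Sigma,\cH)\longrightarrow\{\text{weight $2r$ forms on }X'-\Sigma\}
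\]
such that $\omega_{\gamma(c)}$ represents $c$. It is compatible with enlarging $\Sigma$ and with Hecke correspondences. If $c$ has no residue at a point of $\Sigma$, then $c$ extends across that point. The extension is again in $\Fil^1$ by strictness, so $\gamma(c)$ is holomorphic there.

For a finite set $T$ disjoint from $\Sigma$, classes in $H^1_\dR(Y'-\Sigma,T;\cH)$ are pairs $(\omega,s)$ with $s\in\cH_T$, modulo the pairs $(\nabla F,F|_T)$. The same quasi-isomorphism shows that a lift to $\Fil^i$ of a class $c\in\Fil^i$ has the form
\begin{equation}\label{lift}
(\omega_{\gamma(c)},s),\qquad s\in\Fil^i\cH_T .
\end{equation}
We use this with $i=r\pm k$, which lies in the required range because $k<r$.

\subsection{Heights as integrals}
We consider non-cuspidal residue discs of $X$ if $p\nmid N$, and of $Z$ if $p\,\|\,N$. On such a disc $\cH$ has a basis of horizontal sections. Their span is identified with the fiber $\cH_{\bar y}$ given by crystalline cohomology, compatibly with isogenies. Summing the vectors of a cycle $y'$ in each disc gives its reduction $\red(y')\in\bigoplus\cH_{\bar y}$. We call $y'$ \emph{balanced} if $\red(y')=0$. Reduction commutes with the Hecke operators prime to $p$. In particular, $x$ is balanced when $p$ is not split, by the choice of $T_0$.

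Let $y'$ be balanced. Suppose that $\omega$ has an analytic primitive $F$ on a union of discs and annuli containing $|y'|$, with at most one in each residue disc. Then
\[
\int_{y'}\omega=(F|_{|y'|},y')
\]
does not depend on $F$.

\begin{proposition}\label{integral}
Let $y'$ be a balanced Tate cycle of $\cL^-$. Assume one of the following.
\begin{itemize}
\item[(i)] The residue discs meeting $|y'|$ do not meet $|x|$.
\item[(ii)] The prime $p$ is not split, $Z(\eta)$ does not meet $|x|$, and $|y'|$ lies in the open annuli of $Z(\eta)-Z$.
\end{itemize}
Then $J(c,y')=\epsilon\int_{y'}\omega_{\gamma(c)}$ for all $c\in\Fil^0\mathsf D(\mathsf E_x)$, where $\epsilon$ is a universal sign.
\end{proposition}

\begin{proof}
Put $T=|y'|$. Let $\mathcal A\supset T$ be a union of closed dagger discs in case (i), and of closed dagger annuli in case (ii). We take one inside each of the relevant open discs or annuli.

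Every class in $\mathsf D(\mathsf E_x)$ is exact on $\mathcal A$. In case (i) this is clear. In case (ii), pair the class with a horizontal section on the residue disc. The residue of the resulting differential along the annulus is the sum of its residues inside the disc, and this is zero because $x$ is balanced.

Let $\widetilde{\mathsf D}$ be the preimage of $\mathsf D(\mathsf E_x)$ in $H^1_\dR(Y-|x|,T;\cH)$. Then $\mathsf D(\mathsf E_{x,y'})$ is the quotient of $\widetilde{\mathsf D}$ by the kernel of the linear form $y'$ on $\cH_T$. By exactness, restriction to $(\mathcal A,T)$ maps $\widetilde{\mathsf D}$ into $\cH_T/H^0_\dR(\mathcal A,\cH)$. Since $y'$ is balanced, it defines a linear form on this quotient. We obtain a retraction
\[
\mathsf r:\mathsf D(\mathsf E_{x,y'})\longrightarrow\mathsf D(\Qb(1)),\qquad\mathsf r(\omega,s)=(s,y')-\int_{y'}\omega .
\]

The kernel of $\mathsf r$ is the image of the kernel of restriction. By Theorem \ref{kernel} it is a Weil--Deligne subrepresentation, after enlarging the base field. So $\mathsf r$ is a morphism of Weil--Deligne representations. By purity it kills $\mathsf D(V^+)$, and on $\mathsf D_0$ it is the projection defined by Frobenius. Thus $\mathsf r$ is the projection that defines $J$, up to the normalizing sign.

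Now evaluate $\mathsf r$ on the lift \eqref{lift} of $c$. We have $(s,y')=0$, because $y'$ respects filtrations and $\Fil^0\mathsf D(\Qb(1))=0$. The formula follows.
\end{proof}

\subsection{Moving the two cycles}
Put $Y_1=Y_0(N_0p)$, with projection $\pr:Y_1\to Y$. We pull back forms and classes along $\pr$ without changing notation. Choose $\eta$ so small that $Z(\eta)$ contains no supersingular point above $|x|$.

If $p$ splits, let $\fp$ now denote the prime determined by $\tau$. The curves in the supports of $x$ and $y$ have CM by orders of conductor prime to $p$, and $E[\fp]$ is their canonical subgroup. Let $\sF$ be the operator on such cycles given by the isogeny $E\to E/E[\fp]$. When a level $p$ structure $E[\fp]$ or $E[\bar\fp]$ is present, $\sF$ keeps its type. We have $\sF x_\fa^\pm=p^tx_{\fa\fp}^\pm$, and $\sF$ commutes with $T_{m_0}$. Hence
\begin{equation}\label{Feigen}
\sF x=\chi(\fp)p^t\,x,\qquad\sF y=\bar\chi(\fp)p^t\,y .
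\end{equation}

\begin{lemma}\label{movey}
There are a polynomial $Q$ and a balanced cycle $y'$ on $Y_1$, supported in $Z$ or in the open annuli of $Z(\eta)-Z$, with the following property. If $Q=\sum Q_iX^i$, then
\[
\sum_iQ_i\,T_{mp^i}\,y=\pr(T_my')\qquad\text{for good }m,
\]
where on the right $T_p$ means $U$. The polynomial $Q$ is prime to $\Pi$, except that it has a simple zero at $\alpha$ in the exceptional case with $\bar\fp\mid\fn$.
\end{lemma}

\begin{proof}
If $p\,\|\,N$, put $y_1=y$. If $p\nmid N$, replace each $(E,C,\sv)$ in $y$ by the sum of the triples $(E',\psi(C+E[p]),\psi_*\sv)$, over the quotients $\psi:E\to E'$ of degree $p$. Call the result $y_1$. Counting cyclic subgroups gives
\[
\pr(U^{n+1}y_1)=(T_{p^{n+2}}-p^{2r-2}T_{p^n})\,y\qquad(n\ge0).
\]
The roots $\pm p^{r-1}$ of $X^2-p^{2r-2}$ are not roots of $\Pi$ when $p\nmid N$. So in either case it is enough to find a suitable polynomial in $U$ which takes $y_1$ to a balanced cycle with the required support.

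We first arrange the support. If $p$ is not split, then $y_1$ has supersingular reduction. By the theory of the canonical subgroup, $U^ly_1$ is supported in the open annuli of $Z(\eta)-Z$ for large $l$ \cite[\S\S3--4]{Buz}.

If $p$ splits, then $U$ preserves cycles supported in $Z$. It sends a triple with level $p$ structure $E[\bar\fp]$ to its image under $\sF$, plus a cycle supported in $Z$. The part of $y_1$ outside $Z$ is $\sF y$ with level structure $E[\bar\fp]$ if $p\nmid N$. If $p\,\|\,N$, it is $y$ when $\bar\fp\mid\fn$ and $0$ when $\fp\mid\fn$. By \eqref{Feigen}, it is removed by $U-\bar\chi(\fp)p^t$, and no factor is needed in the last case. The number $\bar\chi(\fp)p^t$ has absolute value $p^{r-1}$, and it is irrational if $k>0$. So it is a root of $\Pi$ only in the exceptional case.

Next we balance the resulting cycle $y_2$. On $Z(\eta)$, each of the $p$ isogenies defining $U$ reduces to the Verschiebung $\mathrm{Ver}$. So $\red(Uy_2)=p\,\mathrm{Ver}_*\red(y_2)$. For a suitable $l$, the isogeny $\mathrm{Ver}^l$ is an endomorphism of every reduction that occurs, and it preserves the level structure. It equals $p^{l/2}$ in the supersingular case, and a fixed generator of $\bar\fp^l$ in the ordinary case. All the vectors in $y_2$ are images of multiples of $\sv^-$ under isogenies. So $\mathrm{Ver}^l_*$ acts on them by a single scalar, of absolute value $p^{(r-1)l}$. Hence $(U^l-\mu)y_2$ is balanced for some $\mu$ with $|\mu|=p^{rl}$. The polynomial $X^l-\mu$ is prime to $\Pi$.
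\end{proof}

\begin{lemma}\label{movex}
Put $Q'=1$ if $p$ is not split, or if $p\,\|\,N$ and $\bar\fp\mid\fn$. Otherwise put $Q'=X-\chi(\fp)p^t$. Then $g=Q'(U)\gamma(c_\tau)$ lies in $M_{2r}(\eta)$. Outside the exceptional case, $[eg]=Q'(U)\Psi_\tau$.
\end{lemma}

\begin{proof}
When $Q'=1$, the class $c_\tau$ has no poles in $Z(\eta)$. In the remaining cases its poles in $Z$ are Heegner points with their canonical subgroups. The residue of $U\omega$ at a point of $Z$ comes from the point of which it is the canonical quotient. So $U$ acts on residues in $Z$ as $\sF$. By \eqref{Feigen}, $Q'(U)c_\tau$ has no residues in $Z$, and its other poles have ordinary reduction. Thus $g=\gamma(Q'(U)c_\tau)$ is holomorphic on $Z(\eta)$.

Write $c_\tau=\Psi(c_\tau)+c_0$, so that $c_0$ spans the Weil--Deligne complement of $\mathsf D(V^+)$ in $\mathsf D(\mathsf E_x)$. The first term contributes $Q'(U)\Psi_\tau$ to $[eg]$. The class $Q'(U)c_0$ has no poles in $Z$, and it is a Frobenius eigenvector with the same eigenvalue as the residue $x$. By Lemma \ref{separate}, it is enough to check that this eigenvalue does not occur on $\HH$.

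Let $\Phi$ be a Frobenius element of a large field, of residue degree $l$. The eigenvalue has absolute value $p^{rl}$, which settles the case $p\nmid N$. If $p\,\|\,N$, then $\Phi$ acts on $\HH$ by $(p\alpha)^l$. On $c_0$ it acts by a root of unity times $(\chi(\fp')p^{t+1})^l$, for a prime $\fp'$ above $p$. These are different if $k>0$.

If $p\,\|\,N$ and $k=0$, then $x=x_\chi$ is an eigenvector for $\operatorname{Gal}(H/K)$, by the reciprocity law for Heegner points. So we may take for $\Phi$ a Frobenius element of $K_\fp=\Q_p$. The two eigenvalues are then $p\alpha$ and $\chi(\fp)^{\pm1}p^r$. They agree only in the exceptional case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $Q_\tau$ and $y'$ from Lemma \ref{movey}, and $Q'_\tau$ and $g_\tau$ from Lemma \ref{movex}. Parts (3) and (4) follow from these lemmas. For (4), note that $Q_\tau$ can vanish at $\alpha$ only if $\bar\fp\mid\fn$, and $Q'_\tau$ only if $\fp\mid\fn$.

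For $g\in M_{2r}(\eta)$, define $\Lambda_\tau(g)=\epsilon\int_{y'}\omega_g$. Explicitly, expand $\omega_g$ in a horizontal basis and a coordinate $z$ on each disc or annulus, discard any term in $dz/z$, and integrate term by term. The points of $y'$ lie in the open discs or annuli, so $\Lambda_\tau$ is continuous.

Let $m$ be good, and put $y''=T_mQ'_\tau(U)y'$. This cycle is balanced and is supported in the same region as $y'$. If $p$ is not split, then $\pr(y'')$ satisfies condition (ii) of Proposition \ref{integral}. If $p$ splits, it satisfies condition (i). Indeed, a common reduction would give an isogeny between the ordinary reductions of two Heegner curves, of degree $m_0$ times a good integer. This isogeny would lift to characteristic $0$, and its degree would be the norm of an ideal, which is impossible.

On $\cH$-valued differentials, $T_m$ acts by $\sum\psi^*$. This action commutes with $\nabla$, is adjoint to the action on cycles, and sends $\omega_g$ to $\omega_{T_mg}$. So it takes a primitive of $\omega_{\gamma(c_\tau)}$ on the discs or annuli containing $y''$ to a primitive on those containing $y'$. By Lemma \ref{movey} and Proposition \ref{integral},
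\[
\bigl(Q_\tau(U)Q'_\tau(U)\mathsf d^\tau\bigr)_m=J(c_\tau,\pr y'')=\epsilon\int_{y''}\omega_{\gamma(c_\tau)}=\epsilon\int_{y'}\omega_{T_mg_\tau}=\Lambda_\tau(T_mg_\tau).
\]
This proves (1).

For (2), make the same computation with $\omega_f$ in place of $c_\tau$ and without the factor $Q'_\tau$. The number $J(\omega_f,T_my)$ depends linearly on the $f$-component of the Abel--Jacobi class of $T_my$, so it equals $a_m(f)\,l_\tau$. Hence $\Lambda_\tau(T_mf)=l_\tau\,a_m(Q_\tau(U)f)$.
\end{proof}

\end{document}
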